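\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Construction}[Thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{On varieties without pluri-forms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every algebraically closed field of positive characteristic we construct a smooth projective variety $X$ which satisfies $H^0(X,\Omega_X^{\otimes m})=0$ for all $m>0$ and is not separably rationally connected. Thus Mumford's conjectural criterion fails in every positive characteristic.
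\end{abstract}

\maketitle

\section{Introduction}

Castelnuovo's criterion recognises rational surfaces by the absence of differential forms. In higher dimension the role of rational surfaces is played by the \emph{separably rationally connected} varieties. These are the smooth projective varieties $X$ which admit a morphism $g:\PP^1\to X$ with $g^*T_X$ ample. No positive tensor power of the cotangent bundle of such a variety has a nonzero section, and the converse is known as Mumford's conjecture (see \cite{Ko2}, IV.3.8 and the discussion following it).

\begin{Conj}[Mumford]\label{conj}
Let $X$ be a smooth projective variety over an algebraically closed field. If $H^0(X,\Omega_X^{\otimes m})=0$ for all $m>0$, then $X$ is separably rationally connected.
\end{Conj}

The conjecture is most often stated over the complex numbers, where the word ``separably'' is superfluous. There it holds in dimension at most three \cite{KMM}, and by \cite{GHS} and \cite{BDPP} it follows in general from the non-vanishing conjecture for the canonical class. Campana, Demailly and Peternell \cite{CDP} proved a version in which the tensor powers are twisted by ample line bundles. See \cite{LP} for further results.

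In positive characteristic the conjecture is true for surfaces. Indeed the hypothesis gives $p_g=P_2=0$ and, by Igusa's inequality \cite{Ig}, a trivial Albanese variety, so Zariski's form of Castelnuovo's criterion \cite{Za} applies. Many varieties are known to be rationally chain connected without being separably rationally connected, for example the unirational surfaces of general type and the inseparable cyclic covers of Koll\'ar \cite{Ko1} and Totaro \cite{To}. All of these agree with the conjecture, since the obstruction in each case is a section of some $\Omega_X^{\otimes m}$. Intermediate notions of connectedness, and their relation to differential forms, are studied by Shen \cite{Sh} and Gounelas \cite{Go}.

We show that the conjecture is false in every positive characteristic. It remains false if symmetric powers and all other polynomial functors are allowed along with tensor powers. Let us say that $X$ \emph{has no pluri-forms} if $H^0(X,\sT(\Omega_X))=0$ for every homogeneous polynomial representation $\sT$ of positive degree (see Subsection~\ref{sub:rep}).

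\begin{Thm}[Main Theorem]\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$. There is a smooth projective variety $X$ over $k$ such that
\begin{enumerate}
\item $X$ has no pluri-forms, so in particular $H^0(X,\Omega_X^{\otimes m})=0$ for all $m>0$;
\item $H^i(X,\cO_X)=0$ for all $i>0$;
\item there is a surjective morphism from $X$ to a smooth rational fivefold which contracts every free rational curve of $X$.
\end{enumerate}
\end{Thm}

By (3), two general points of $X$ are not joined by any chain of free rational curves. So $X$ is not separably rationally connected, and not even freely rationally connected in the sense of \cite{Sh}. Taking products with projective spaces we obtain the following.

\begin{Cor}\label{cor}
Over every algebraically closed field of positive characteristic, Conjecture~\ref{conj} fails in all sufficiently large dimensions.
\end{Cor}

The main step is a general construction. It places an arbitrary line bundle inside a sheaf of differential forms, and keeps all the other pluri-forms under control.

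\begin{Thm}\label{realise}
Let $B$ be a smooth projective variety of odd dimension over $k$, and let $M$ be any line bundle on $B$. There are a smooth projective variety $X$, of some dimension $n$, and a surjective morphism $\pi:X\to B$ with the following properties.
\begin{enumerate}
\item $\pi^*M$ is a subsheaf of $\Omega_X^{n-1}$.
\item $H^i(X,\cO_X)\simeq H^i(B,\cO_B)$ for all $i$.
\item Suppose that
\begin{equation}\label{hyp}
H^0\bigl(B,\sT(\Omega_B)\otimes(M\otimes\omega_B^{-1})^{j}\bigr)=0
\end{equation}
for every homogeneous polynomial representation $\sT$ and every $j\ge0$ with $\deg\sT+j>0$. Then $X$ has no pluri-forms.
\end{enumerate}
\end{Thm}

\begin{Rem}
Our results say nothing about characteristic zero. The varieties of Theorem~\ref{main} are rationally chain connected (Remark~\ref{rcc}), so we do not decide whether the absence of pluri-forms implies this weaker property. Their dimension is large and grows with $p$.
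\end{Rem}

Here is an outline of the argument. The variety $X$ is a resolution of a family over $B$ of \emph{strange} hypersurfaces of degree $N$ in $\PP^N$. This means that all tangent hyperplanes of a fibre pass through one point, the vertex. By Koll\'ar's method \cite{Ko1} such a family carries an invertible sheaf of $(n-1)$-forms. In degree $N$ this sheaf is trivial on the fibres, so it comes from $B$. We let the vertex move with the point of $B$, and we build the equation out of the linear syzygies of its coordinates. This allows us to prescribe the resulting line bundle on $B$ at will. To show that there are no other pluri-forms we prove a vanishing theorem on the fibres. It is modelled on the results of Br\"uckmann--Rackwitz \cite{BR} and Schneider \cite{Sc} for subvarieties of small codimension, and on the use of the tangent map by Bogomolov--De Oliveira \cite{BO}.

It remains to find a line bundle $M$ which is positive on all moving curves but satisfies (\ref{hyp}). For this we use a $\PP^1$-bundle in the manner of Cutkosky \cite{Cu}, together with a standard example from convex optimisation: a pair of linear matrix inequalities whose only solution is $\sqrt2$.

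Section 2 collects some elementary facts. In Section 3 we construct the pair $(B,M)$. Section 4 contains the vanishing theorem for a single strange hypersurface. In Section 5 we construct the family and prove Theorems~\ref{realise} and~\ref{main}. The isolated singularities of the family are treated in the appendix.

\begin{Rem}
We keep the following conventions.
\begin{enumerate}
\item The field $k$ is algebraically closed of characteristic $p>0$. Varieties are integral, and points are closed unless we say otherwise.
\item $\PP(\cE)=\mathrm{Proj}(\Sym\,\cE)$. A subbundle is a subsheaf with locally free quotient.
\item Pull-backs of line bundles are often denoted by the same letter.
\end{enumerate}
\end{Rem}

\section{Preliminaries}

\subsection{Polynomial representations}\label{sub:rep}
A finite-dimensional representation $\sT$ of $\GL_r$ is \emph{homogeneous polynomial of degree $m$} if its matrix coefficients are forms of degree $m$ in the entries of a matrix. Its subquotients then have the same property. For a vector bundle $\cE$ of rank $r$ we write $\sT(\cE)$ for the associated bundle. Examples are $\cE^{\otimes m}$, $\Sym^m\cE$, $\bigwedge^m\cE$ and their Frobenius pull-backs.

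\begin{Lem}\label{filtration}
Suppose that $\cE$ is filtered by subbundles with successive quotients $\cE_1,\dots,\cE_l$, and let $\sT$ be homogeneous polynomial of degree $m$. Then $\sT(\cE)$ is filtered by subbundles with successive quotients of the form $\sT_1(\cE_1)\otimes\dots\otimes\sT_l(\cE_l)$, where the $\sT_i$ are simple homogeneous polynomial representations and $\sum\deg\sT_i=m$.
\end{Lem}

\begin{proof}
The filtration reduces the structure group of $\cE$ to a parabolic subgroup. Take a composition series of $\sT$ for this subgroup. The unipotent radical acts trivially on each simple factor, and a simple module for the Levi quotient is a tensor product of simple modules for its factors.
\end{proof}

\begin{Lem}\label{simple}
Let $\sT$ be a simple homogeneous polynomial representation of $\GL_r$ of degree $m$, with $r\ge2$. There are integers $i,j\ge0$ with $i+rj=m$ such that, for every vector bundle $\cE$ of rank $r$, the bundle $\sT(\cE)$ is a subbundle of
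$$\Sym^i(\cE^{\oplus(r-1)})\otimes(\det\cE)^j.$$
\end{Lem}

\begin{proof}
Let $j$ be maximal such that $\det^j$ divides all matrix coefficients of $\sT$. Then $\sT'=\sT\otimes\det^{-j}$ is simple and homogeneous polynomial of degree $i=m-rj$, so the monoid of all $r\times r$ matrices acts on it. Some matrix coefficient of $\sT'$ is not divisible by the irreducible polynomial $\det$. Hence some matrix of rank $r-1$ acts by a nonzero operator, and therefore so does $e=\mathrm{diag}(1,\dots,1,0)$.

Choose a nonzero linear form $\varphi$ on $\sT'$ with $\varphi\circ e=\varphi$. For $v\in\sT'$, the function $h\mapsto\varphi(hv)=\varphi(ehv)$ is a form of degree $i$ in the first $r-1$ rows of the matrix $h$. We obtain a nonzero equivariant map $\sT'\to\Sym^i((k^r)^{\oplus(r-1)})$. It is injective because $\sT'$ is simple.
\end{proof}

\subsection{Free rational curves}
Let $X$ be a smooth projective variety. A nonconstant morphism $g:\PP^1\to X$ is \emph{free} if $g^*T_X$ is globally generated, and \emph{very free} if $g^*T_X$ is ample. Both conditions are open, and the deformations of a free curve sweep out a dense subset of $X$ (\cite{Ko2}, II.3). A smooth projective rational variety contains very free curves (\cite{Ko2}, IV.3).

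\begin{Lem}\label{free}
\begin{enumerate}
\item A separably rationally connected variety has no pluri-forms.
\item If $L$ is an invertible subsheaf of $\Omega^q_X$ and $g$ is free, then $\deg g^*L\le0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) If $g$ is very free and $\deg\sT>0$, then $g^*\sT(\Omega_X)$ is filtered by line bundles of negative degree, by Lemma~\ref{filtration}. So a section of $\sT(\Omega_X)$ vanishes on all very free curves, and these are dense.

(2) After deforming $g$ we may assume that $g^*L\to g^*\Omega_X^q$ is nonzero. The target is a sum of line bundles of degree at most $0$.
\end{proof}

\subsection{Linear syzygies}
The following fact is well known. What matters to us is that the twist does not depend on $e$.

\begin{Lem}\label{syzygy}
Let $H$ be a very ample line bundle on a projective variety $B$, let $e\ge1$, and let $\cK$ be the kernel of the surjection $\Sym^eH^0(B,H)\otimes\cO_B\to H^e$. Then $\cK\otimes H$ is globally generated.
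\end{Lem}

\begin{proof}
Given $b\in B$, choose a basis $x_0,\dots,x_l$ of $H^0(B,H)$ with $x_0(b)\ne0$ and $x_i(b)=0$ for $i\ge1$. The fibre of $\cK$ at $b$ is spanned by the elements $x_i\mu$, where $i\ge1$ and $\mu$ is a monomial of degree $e-1$. The global section $(x_i\mu)\otimes x_0-(x_0\mu)\otimes x_i$ of $\cK\otimes H$ has the value $(x_i\mu)\otimes x_0(b)$ at $b$.
\end{proof}

\section{An example of a rational fivefold}

\subsection{Divisors on the square of an elliptic curve}
If $p\ne3$, let $E$ be the elliptic curve $y^2+y=x^3$, and let $G=\mu_3$ act by scaling $x$. If $p=3$, let $E$ be the curve $y^2=x^3-x$, and let $G$ be the group of order $4$ generated by $(x,y)\mapsto(-x,\sqrt{-1}\,y)$. The diagonal action of $G$ on $S_0=E\times E$ is free outside a finite set. Let $S\to S_0/G$ be the minimal resolution.

\begin{Lem}
The surface $S$ is rational.
\end{Lem}

\begin{proof}
The functions $u=x_1/x_2$ and $v=y_1/y_2$ on $S_0$ are invariant. If $p\ne3$, the equations of the two factors give $y_2=(u^3-v)/(v^2-u^3)$. If $p=3$, they give $x_2^2=(v^2-u)/(v^2-u^3)$. In both cases $k(S_0)=k(u,v)(x_2,y_2)$ has degree at most $|G|$ over $k(u,v)$. Hence $k(S)=k(u,v)$.
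\end{proof}

The curves $F_1=\{0\}\times E$, $F_2=E\times\{0\}$ and the diagonal $\Delta$ are $G$-invariant. Put $\Pi=F_1+F_2-\Delta$, so that
$$F_i^2=0,\qquad F_1\cdot F_2=1,\qquad \Pi\cdot F_i=0,\qquad \Pi^2=-2.$$
For $t\in\mathbb R$ define
$$\Theta'(t)=tF_1+2tF_2+2\Pi,\qquad \Theta''(t)=2F_1+F_2+t\Pi.$$
Then
\begin{equation}\label{squares}
\Theta'(t)^2=4(t^2-2),\qquad \Theta''(t)^2=2(2-t^2).
\end{equation}

\begin{Lem}\label{theta}
\begin{enumerate}
\item For $t\in\mathbb Q$, one of $\Theta'(t)$, $\Theta''(t)$ has no positive multiple which is numerically equivalent to an effective divisor.
\item Both $\Theta'(\sqrt2)$ and $\Theta''(\sqrt2)$ have positive degree on every curve of $S_0$.
\end{enumerate}
\end{Lem}

\begin{proof}
An effective divisor on an abelian surface has non-negative square, so (1) follows from (\ref{squares}). The two classes in (2) have square zero and positive degree on the ample class $F_1+F_2$. Thus they lie in the closed positive cone, as does the class of any curve. By the Hodge index theorem, two nonzero classes in this cone have positive product unless they are proportional. Since $F_1,F_2,\Pi$ are linearly independent, neither class in (2) is proportional to a rational class.
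\end{proof}

\subsection{The fivefold}
Put $c=|G|$. By taking norms of local equations we see that $cF_1$, $cF_2$ and $c\Delta$ are pull-backs of Cartier divisors on $S_0/G$. Let $P'(t)$ and $P''(t)$ be the $\mathbb R$-divisors on $S$ obtained by descending $c\Theta'(t)$ and $c\Theta''(t)$ to $S_0/G$ and pulling back to $S$. On $S\times S$ we put
$$P(t)=\mathrm{pr}_1^*P'(t)+\mathrm{pr}_2^*P''(t),\qquad L_0=\cO(P(1)),\qquad L_1=\cO(P(2)).$$
Note that $P(t)$ is an affine function of $t$. Finally let
$$B=\PP(L_0\oplus L_1)\longrightarrow S\times S,\qquad M=\cO_B(1).$$
Then $B$ is a smooth projective rational variety of dimension $5$, and $H^i(B,\cO_B)=0$ for $i>0$.

\begin{Prop}\label{base}
\begin{enumerate}
\item There is a dense open subset $B^\circ\subset B$ such that $M\cdot C>0$ for every irreducible curve $C$ meeting $B^\circ$.
\item The pair $(B,M)$ satisfies (\ref{hyp}) whenever $j\ge0$ and $\deg\sT+j>0$.
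\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $\Sigma_i$ be the zero divisor of the natural map $L_i\to M$, and put $\tau=\sqrt2-1\in(0,1)$. Since $M\simeq L_i\otimes\cO(\Sigma_i)$ for $i=0,1$, we have
$$M\equiv(1-\tau)\Sigma_0+\tau\Sigma_1+P(\sqrt2).$$
Let $B^\circ$ be the complement of $\Sigma_0\cup\Sigma_1$ and of the preimages of the exceptional curves of the two copies of $S$. Let $C$ meet $B^\circ$. If $C$ is a fibre of $B\to S\times S$, then $M\cdot C=1$. Otherwise one of the two images of $C$ in $S_0/G$ is a curve, so $P(\sqrt2)\cdot C>0$ by Lemma~\ref{theta}(2). As $\Sigma_i\cdot C\ge0$, we get $M\cdot C>0$.

(2) The case $j=0$ is Lemma~\ref{free}(1), so let $j>0$. Let $U\subset S_0\times S_0$ be the open set on which $G\times G$ acts freely. Its complement has codimension two, and there is an \'etale morphism $U\to S\times S$. Put $B_U=B\times_{S\times S}U$. It is enough to prove the vanishing on $B_U$.

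As $\Omega_U$ is trivial, $\Omega_{B_U}$ is an extension of
$$\omega_{B_U}\simeq M^{-2}\otimes L_0\otimes L_1$$
by a trivial bundle. By Lemma~\ref{filtration}, the pull-back of the bundle in (\ref{hyp}) is filtered by line bundles $M^j\otimes\omega_{B_U}^{a}$ with $a\in\mathbb Z$. The direct image on $U$ of such a line bundle is either zero or
$$\Sym^{j-2a}(L_0\oplus L_1)\otimes(L_0\otimes L_1)^a.$$
This is a sum of line bundles $L_0^{a_0}\otimes L_1^{a_1}$ with $a_0,a_1\in\mathbb Z$ and $a_0+a_1=j$. On $U$, such a line bundle is the restriction of
$$\cO_{S_0}(cj\Theta'(t))\boxtimes\cO_{S_0}(cj\Theta''(t)),\qquad t=1+a_1/j\in\mathbb Q.$$
Sections over $U$ extend to $S_0\times S_0$. There are no nonzero sections there, by Lemma~\ref{theta}(1) and the K\"unneth formula.
\end{proof}

\section{Forms on a strange hypersurface}\label{sec:strange}

Let $N\ge4$, and let $\ell_0,\dots,\ell_{N-1},\zeta$ be homogeneous coordinates on $\PP^N$. In this section $F\subset\PP^N$ is the hypersurface defined by a form $s$ of degree $N$, and we assume that
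\begin{enumerate}
\item[a)] $\partial s/\partial\zeta=0$;
\item[b)] $F$ does not contain the vertex $\{\ell_0=\dots=\ell_{N-1}=0\}$;
\item[c)] $F$ has only finitely many singular points.
\end{enumerate}
Let $F^\circ$ be the smooth locus of $F$, and let $\rho:F^\circ\to\PP^{N-1}$ be the projection from the vertex. By a), the conormal bundle $\cO(-N)$ of $F^\circ$ lies in the subbundle $\rho^*\Omega_{\PP^{N-1}}$ of $\Omega_{\PP^N}|_{F^\circ}$. Define
$$\cR_F=\rho^*\Omega_{\PP^{N-1}}/\cO(-N).$$
This is a vector bundle of rank $N-2$ on $F^\circ$ with trivial determinant.

\begin{Prop}\label{vanishing}
If $i,c\ge0$ and $i+c>0$, then
$$H^0\bigl(F^\circ,\Sym^i(\cR_F^{\oplus(N-3)})\otimes\cO(-c)\bigr)=0.$$
\end{Prop}

\begin{proof}
Let $K$ be the vector space spanned by $\ell_0,\dots,\ell_{N-1}$. By the Euler sequence, $\cR_F(1)$ is a subbundle of the vector bundle
$$\widetilde\cR=\mathrm{coker}\bigl(ds:\cO(1-N)\to K\otimes\cO_{F^\circ}\bigr).$$
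It therefore suffices to show that $\Sym^i(\widetilde\cR^{\oplus(N-3)})\otimes\cO(-i-c)$ has no nonzero section.

For $v\in K^\vee$ put $\partial_vs=\sum_a v(\ell_a)\,\partial s/\partial\ell_a$, a form of degree $N-1$. The total space of the dual of $\widetilde\cR^{\oplus(N-3)}$ is the smooth variety
$$T=\{(x,v_1,\dots,v_{N-3})\in F^\circ\times(K^\vee)^{N-3}\ :\ \partial_{v_a}s(x)=0\text{ for all }a\}.$$
A section of $\Sym^i(\widetilde\cR^{\oplus(N-3)})\otimes\cO(-i-c)$ is the same thing as a section $\sigma$ of the pull-back of $\cO(-i-c)$ to $T$ which is homogeneous of degree $i$ along the fibres of $T\to F^\circ$.

Fix a point $(x,v)\in T$. The $N-3$ forms $\partial_{v_a}s$ cut out a closed subset of $F$ containing $x$. Since $\dim F=N-1$, all its components have dimension at least $2$. By c), there is a hyperplane through $x$ which misses the singular points of $F$. Intersecting with it, we find a projective variety $C$ of positive dimension with
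$$x\in C\subset F^\circ,\qquad C\times\{v\}\subset T.$$
Since $H^0(C,\cO_C(-i-c))=0$, the section $\sigma$ vanishes at $(x,v)$. This point was arbitrary and $T$ is reduced, so $\sigma=0$.
\end{proof}

\section{Families of strange hypersurfaces}

Let $B$ be a smooth projective variety of odd dimension $d$, and let $M$ be a line bundle on $B$.

\subsection{The linear system}

\begin{Construction}
Fix a very ample line bundle $H$ on $B$. For $e\ge1$ put
$$A=H^e,\qquad D=M\otimes\omega_B^{-1}\otimes A.$$
Choose $e$ so large that $D\otimes H^{-p-2}$ is globally generated. Then the sections of $D\otimes H^{-p}$, and those of $D$, generate $2$-jets at every point.

Let $V$ be the direct sum of $\Sym^eH^0(B,H)$ and an auxiliary vector space, chosen so that
$$\dim V=N+1,\qquad p\mid N,\qquad N\ge d+3.$$
Let $\nu:V\otimes\cO_B\to A$ be the evaluation map on the first summand and zero on the second. Its kernel $\cK$ has rank $N$ and determinant $A^{-1}$. By Lemma~\ref{syzygy}, $\cK\otimes H$ is globally generated.

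Put $W=\PP(V)\times B$, and let $\Gamma\subset W$ be the graph of the morphism $B\to\PP(V)$ given by $\nu$. We regard sections of $\cK\otimes H$ as sections of $\cO(1)\boxtimes H$ on $W$. Their common zero locus is $\Gamma$. Let $\Lambda\subset H^0(W,\cO(N)\boxtimes D)$ be the span of the sections of the following two types:
\begin{enumerate}
\item[(I)] $g^p\delta$, with $g\in\Sym^{N/p}V$ and $\delta\in H^0(B,D)$;
\item[(II)] $g^p\ell_1\cdots\ell_p\,\delta$, with $g\in\Sym^{N/p-1}V$, $\ell_i\in H^0(B,\cK\otimes H)$ and $\delta\in H^0(B,D\otimes H^{-p})$.
\end{enumerate}
We put $n=N-1+d=\dim W-1$. If $p=2$, then $n$ is even.
\end{Construction}

Projection from $\Gamma$ is a smooth morphism
$$\rho:W\setminus\Gamma\longrightarrow Y:=\PP(\cK)$$
over $B$, with $\rho^*\cO_Y(1)=\cO(1)$. We have
\begin{equation}\label{canonical}
\omega_{Y/B}=\cO_Y(-N)\otimes A^{-1},\qquad \Omega_{(W\setminus\Gamma)/Y}=\cO(-1)\otimes A.
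\end{equation}

The variety $W\setminus\Gamma$ is covered by finitely many \emph{charts} of the following kind. Take an open set $B'\subset B$ with \'etale coordinates $t_1,\dots,t_d$ and with trivialisations of $H$ and $D$. Take global sections $\ell_0,\dots,\ell_{N-1}$ of $\cK\otimes H$ which form a basis over $B'$, and an element $\zeta\in V$ such that $\nu(\zeta)$ has no zero on $B'$. The chart is the locus $\ell_0\ne0$ over $B'$. It is isomorphic to $B'\times\mathbb A^N$, with coordinates
$$u_i=\ell_i/\ell_0\quad(1\le i\le N-1),\qquad z=\zeta/\ell_0,$$
and $\rho$ is the map which forgets $z$. From the shape of (I) and (II) we see that
\begin{equation}\label{strange}
s/\ell_0^N\in\cO(B')[u_1,\dots,u_{N-1},z^p]\qquad\text{for all }s\in\Lambda.
\end{equation}

Given a point $w$ of a chart, denote the functions $u_i-u_i(w)$ and $t_i-t_i(w)$ by $y_1,\dots,y_n$, and put $Z=(z-z(w))^p$. By (\ref{strange}), the Taylor expansion of $s/\ell_0^N$ at $w$ lies in $k[[y,Z]]$. So we have a linear map
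$$\Lambda\longrightarrow J_w:=k[[y,Z]]\big/\bigl((y)^3+Z\cdot(y,Z)\bigr).$$

\begin{Lem}\label{jets}
The map $\Lambda\to J_w$ is surjective.
\end{Lem}

\begin{proof}
Choose $\xi\in V$ not vanishing at $w$. Then $\varepsilon=(\xi/\ell_0)^{N-p}$ is a unit of $k[[y,Z]]$. Put $u_0=1$. The sections
$$\xi^{N-p}\ell_0^{p-2}\ell_i\ell_j\,\delta\qquad(0\le i,j\le N-1)$$
of type (II) have the local expressions $\varepsilon u_iu_j\delta$, where $\delta$ has an arbitrary $2$-jet on $B$. Their images span $\varepsilon\cdot k[y]/(y)^3$, which has codimension one in $J_w$. Now take $\delta\in H^0(B,D)$ not vanishing at $w$. The section $\xi^{N-p}\zeta^p\delta$ of type (I) has the local expression $\varepsilon(Z+z(w)^p)\delta$, and its image lies outside that subspace.
\end{proof}

\begin{Def}\label{standard}
A point $w$ of a hypersurface in a smooth variety of dimension $n+1$ is a \emph{standard singularity} if there are local coordinates $y_1,\dots,y_n,z$ centred at $w$ in which the local equation is a unit of $k[[y,z]]$ times $z^p-f(y)$, where $f\in(y)^2\subset k[[y]]$ has invertible Hessian matrix at the origin.
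\end{Def}

\begin{Prop}\label{bertini}
Let $s\in\Lambda$ be general, let $X_0\subset W$ be its zero scheme, and let $\pi:X_0\to B$ be the projection.
\begin{enumerate}
\item $X_0$ is smooth along $X_0\cap\Gamma$, and $\dim(X_0\cap\Gamma)\le d-1$.
\item Every singular point of $X_0$ is a standard singularity, with respect to the coordinates of a chart.
\item The set $\Xi$ of points of $X_0\setminus\Gamma$ at which the differential of $s$ along $\PP(V)$ vanishes has dimension at most $d$.
\item $X_0$ is integral, and $X^\circ:=X_0\setminus(\Gamma\cup\Xi)$ is smooth and surjective over $B$, with $\pi_*\cO_{X^\circ}=\cO_B$. A general fibre of $\pi$ satisfies a), b), c) of Section~\ref{sec:strange}.
\end{enumerate}
\end{Prop}

\begin{proof}
We use three times the usual count. Let $T$ be a variety, and suppose that a closed subset of $T\times\Lambda$ has codimension at least $c$ in each $\{w\}\times\Lambda$. Then its fibre over a general $s$ has dimension at most $\dim T-c$, and is empty if this number is negative.

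(1) The restriction of $\xi^N\delta$ to $\Gamma\simeq B$ is $\nu(\xi)^N\delta$. Such sections generate $1$-jets at each point of $\Gamma$. So vanishing to order two at a given point of $\Gamma$ imposes $d+1$ conditions, and a general $s|_\Gamma$ has nonzero differential at each of its zeros.

(2) A point $w$ of a chart is a singular point of $X_0$ exactly when the image of $s$ in $J_w$ has the form $\gamma Z+q(y)$, with $\gamma\in k$ and $q$ a quadratic form. By Lemma~\ref{jets} these are $n+1$ independent conditions. The polynomial $\gamma\cdot\det\mathrm{Hess}(q)$ is not identically zero, because $n$ is even when $p=2$. Its vanishing is one more condition. As $n+2>\dim W$, for general $s$ we have $\gamma\neq0$ and $\det\mathrm{Hess}(q)\ne0$ at every singular point. By the implicit function theorem in $k[[y,Z]]$, the local equation is then a unit times $Z-f(y)$, where $f\equiv-q/\gamma$ modulo $(y)^3$.

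(3) In a chart, $\Xi$ is defined by the vanishing of $s$ and of $\partial s/\partial u_1,\dots,\partial s/\partial u_{N-1}$. By Lemma~\ref{jets} these are $N$ independent conditions, and $\dim W=N+d$.

(4) Every fibre of $\pi$ is nonempty of dimension at least $N-1>d$, and it contains at most one point of $\Gamma$. By (3) it meets $X^\circ$. So $X^\circ\to B$ is smooth and surjective, and all fibres of $\pi$ are hypersurfaces. It follows that every component of $X_0$ dominates $B$.

By (1) and (3), the general fibre and the generic fibre miss $\Gamma$ and are smooth outside a finite set. Together with (\ref{strange}), this gives a), b) and c). A hypersurface of dimension at least two which is smooth outside a finite set is geometrically integral and normal. Hence $X_0$ is integral, and the regular functions on the generic fibre of $X^\circ\to B$ are the elements of $k(B)$. Faithful flatness of $X^\circ\to B$ now gives $\pi_*\cO_{X^\circ}=\cO_B$.
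\end{proof}

Fix such an $s$. Let $X\to X_0$ be the resolution of Proposition~\ref{resolution} below. It is projective, and it is an isomorphism over the smooth locus of $X_0$. We denote the morphism $X\to B$ also by $\pi$.

\subsection{Differential forms on $X$}

\begin{Prop}\label{subsheaf}
There is an injection $\pi^*M\to\Omega^{n-1}_X$.
\end{Prop}

\begin{proof}
We first work on the smooth locus of $X_0\setminus\Gamma$. By (\ref{strange}), the conormal bundle $\cO(-N)\otimes D^{-1}$ is a subbundle of $\rho^*\Omega_Y$. Let $\cQ$ be the quotient. By (\ref{canonical}) there is an exact sequence of vector bundles
\begin{equation}\label{seq1}
0\to\cQ\to\Omega_{X_0}\to\cO(-1)\otimes A\to0,
\end{equation}
and
$$\det\cQ=\rho^*\omega_Y\otimes\cO(N)\otimes D=\pi^*(\omega_B\otimes A^{-1}\otimes D)=\pi^*M.$$
Since $\cQ$ has rank $n-1$, we obtain an injection $\pi^*M\to\Omega^{n-1}_{X_0}$ on this open set.

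The injection extends across $X_0\cap\Gamma$, which has codimension at least two and lies in the smooth locus. In a chart it sends a generator of $\pi^*M$ to
$$\pm\,(\partial s/\partial y_i)^{-1}\,dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_n.$$
By Lemma~\ref{extension}, this form has no pole along the exceptional divisors of $X\to X_0$.
\end{proof}

\begin{Prop}\label{noforms}
If $(B,M)$ satisfies the assumption of Theorem~\ref{realise}(3), then $X$ has no pluri-forms.
\end{Prop}

\begin{proof}
It suffices to prove the vanishing on the dense open subset $X^\circ$ of $X$. There the conormal bundle is also a subbundle of $\rho^*\Omega_{Y/B}$. The quotient $\cR$ has rank $N-2$ and fits into an exact sequence
\begin{equation}\label{seq2}
0\to\pi^*\Omega_B\to\cQ\to\cR\to0.
\end{equation}
Hence $\det\cR=\pi^*(M\otimes\omega_B^{-1})$. For a general fibre $F$ of $X_0\to B$ we have $F\cap X^\circ=F^\circ$ and $\cR|_{F^\circ}\simeq\cR_F$.

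Suppose that $H^0(X^\circ,\sT(\Omega_X))\ne0$ for some $\sT$ of degree $m>0$. Apply Lemma~\ref{filtration} to the filtration given by (\ref{seq1}) and (\ref{seq2}). One of the successive quotients has a nonzero section. Applying Lemma~\ref{simple} to the factor associated with $\cR$, we obtain a nonzero section of
$$\pi^*\bigl(\sT_1(\Omega_B)\otimes(M\otimes\omega_B^{-1})^j\otimes A^c\bigr)\otimes\Sym^i(\cR^{\oplus(N-3)})\otimes\cO(-c),$$
where $\sT_1$ is homogeneous polynomial, $i,j,c\ge0$ and
$$\deg\sT_1+i+(N-2)j+c=m.$$
This section is nonzero on a general fibre $F^\circ$, on which the first factor is trivial. Proposition~\ref{vanishing} forces $i=c=0$, and so $\deg\sT_1+j>0$. Since $\pi_*\cO_{X^\circ}=\cO_B$, the section comes from a nonzero element of $H^0(B,\sT_1(\Omega_B)\otimes(M\otimes\omega_B^{-1})^j)$. This contradicts (\ref{hyp}).
\end{proof}

\subsection{Proofs of the theorems}

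\begin{proof}[Proof of Theorem~\ref{realise}]
Parts (1) and (3) are Propositions~\ref{subsheaf} and~\ref{noforms}. The ideal sheaf $\cO(-N)\boxtimes D^{-1}$ of $X_0$ in $\PP^N\times B$ has no cohomology. Hence $H^i(X_0,\cO_{X_0})\simeq H^i(B,\cO_B)$, and (2) follows from Proposition~\ref{resolution}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{realise} to the pair $(B,M)$ of Section 3. Part (1) follows from Proposition~\ref{base}(2), and part (2) from the corresponding vanishing on $B$.

Let $g:\PP^1\to X$ be free, and suppose that $\pi\circ g$ is not constant. This condition is numerical, so it is preserved under deformation of $g$. We may therefore assume that the image of $\pi\circ g$ meets $B^\circ$. Then $\deg g^*\pi^*M>0$ by Proposition~\ref{base}(1). As $\pi^*M$ is a subsheaf of $\Omega_X^{n-1}$, this contradicts Lemma~\ref{free}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
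Let $X$ be as in Theorem~\ref{main}. A very free curve deforms to one through two general points, so by (3) there is none on $X$. A very free curve on $X\times\PP^l$ would project to a very free curve on $X$. On the other hand, $X\times\PP^l$ has no pluri-forms by Lemma~\ref{filtration}, Lemma~\ref{free}(1) and the K\"unneth formula.
\end{proof}

\begin{Rem}\label{rcc}
The variety of Theorem~\ref{main} is rationally chain connected. Indeed, the fibres of $X_0\to B$ are specialisations of smooth Fano hypersurfaces, so they are rationally chain connected (\cite{Ko2}, IV.3 and V.2). Rational curves on $B$ lift to $X_0$ by Tsen's theorem. Finally, $X\to X_0$ is a sequence of blow-ups of points whose exceptional divisors are quadrics.
\end{Rem}

\section{Appendix}

We prove here the two facts about standard singularities which were used above. The resolution and the extension of forms are due to Koll\'ar (\cite{Ko1}; \cite{Ko2}, V.5), and we include short proofs for completeness. Throughout, $X_0$ is an integral hypersurface of dimension $n\ge3$ in a smooth projective variety $W$, and all its singular points are standard in the sense of Definition~\ref{standard}. In particular they are isolated.

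\begin{Prop}\label{resolution}
Successive blow-ups of singular points give a resolution $X\to X_0$, and $H^i(X,\cO_X)\simeq H^i(X_0,\cO_{X_0})$ for all $i$.
\end{Prop}

\begin{proof}
Let $q$ be the quadratic part of $f$. Its partial derivatives $q_1,\dots,q_n$ span the linear forms. So the terms of $f$ of degree $a\ge3$ can be removed, one degree at a time, by substitutions $y_i\mapsto y_i+h_i$ with $h_i\in(y)^{a-1}$. The singularity is therefore formally isomorphic to $z^p=q(y)$.

Consider more generally the double point $z^j=q(y)$, where $j\ge2$ and $j\equiv p\pmod 2$, and blow up the origin. In the chart where $y_i$ generates the exceptional ideal, the strict transform is
$$y_i^{j-2}z'^{\,j}=q(y'),\qquad y'_i=1.$$
At a point of the exceptional divisor we have $2q(y')=0$, since either $j\ge3$ or $p=2$. If such a point were singular, then $q_a(y')=0$ for all $a\ne i$, and Euler's identity would give $q_i(y')=0$ as well. This is impossible because $y'\ne0$.

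The only remaining point is the origin of the chart of $z$, where the strict transform is $z^{j-2}=q(y')$. If $j=2$, this point does not lie on the strict transform. If $j=3$, it is a smooth point. In the other cases we repeat the process with $j-2$ in place of $j$.

Each step is the blow-up $\sigma:W'\to W$ of a double point of the hypersurface. If $\mathcal I$ is the ideal sheaf of the hypersurface and $E$ is the exceptional divisor, then the strict transform has ideal sheaf $\sigma^*\mathcal I\otimes\cO(2E)$. We have $R\sigma_*\cO(aE)=\cO_W$ for $0\le a\le n$. So the cohomology of the structure sheaf of the hypersurface does not change.
\end{proof}

\begin{Lem}\label{extension}
Let $w$ be a singular point of $X_0$, let $s$ be a local equation of $X_0$ at $w$, and let $y_1,\dots,y_n,z$ be coordinates as in Definition~\ref{standard}. The rational form
$$\eta=(-1)^{i-1}(\partial s/\partial y_i)^{-1}\,dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_n$$
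on $X_0$ does not depend on $i$, and it has no pole along any divisor of $X$ lying over $w$.
\end{Lem}

\begin{proof}
On $X_0$ we have $\partial s/\partial z=0$, so $\sum_i(\partial s/\partial y_i)\,dy_i=0$. This gives the independence of $i$. Because the Hessian of $f$ is invertible, the functions $\partial s/\partial y_i$ generate the same ideal of $\cO_{X_0,w}$ as $y_1,\dots,y_n$.

Let $v$ be the valuation of a prime divisor of $X$ over $w$, let $\tau$ be a uniformizer, and put $a=\min_jv(y_j)\ge1$. Choose $i$ with $v(\partial s/\partial y_i)=a$. Write $y_j=\tau^ay'_j$ with $v(y_j')\ge0$, so that
$$dy_j=\tau^a\,dy'_j+a\tau^{a-1}y'_j\,d\tau.$$
A wedge product of $n-1$ of these forms is $\tau^{a(n-1)-1}$ times a form which is regular along the divisor. Thus $\eta$ has order at least $a(n-2)-1\ge0$.
\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[BO]{BO} F. Bogomolov and B. De Oliveira, \emph{Symmetric tensors and geometry of $\PP^N$ subvarieties}, Geom. Funct. Anal. \textbf{18} (2008), 637--656.

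\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[BR]{BR} P. Br\"uckmann and H.-G. Rackwitz, \emph{$T$-symmetrical tensor forms on complete intersections}, Math. Ann. \textbf{288} (1990), 627--635.

\bibitem[CDP]{CDP} F. Campana, J.-P. Demailly and T. Peternell, \emph{Rationally connected manifolds and semipositivity of the Ricci curvature}, in: Recent advances in algebraic geometry, London Math. Soc. Lecture Note Ser. \textbf{417}, Cambridge Univ. Press, 2015, 71--91.

\bibitem[Cu]{Cu} S. D. Cutkosky, \emph{Zariski decomposition of divisors on algebraic varieties}, Duke Math. J. \textbf{53} (1986), 149--156.

\bibitem[Go]{Go} F. Gounelas, \emph{Free curves on varieties}, Doc. Math. \textbf{21} (2016), 287--308.

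\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[Ig]{Ig} J. Igusa, \emph{A fundamental inequality in the theory of Picard varieties}, Proc. Nat. Acad. Sci. U.S.A. \textbf{41} (1955), 317--320.

\bibitem[Ko1]{Ko1} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Ko2]{Ko2} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) \textbf{32}, Springer, 1996.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem[LP]{LP} V. Lazi\'c and T. Peternell, \emph{Rationally connected varieties -- on a conjecture of Mumford}, Sci. China Math. \textbf{60} (2017), 1019--1028.

\bibitem[Sc]{Sc} M. Schneider, \emph{Symmetric differential forms as embedding obstructions and vanishing theorems}, J. Algebraic Geom. \textbf{1} (1992), 175--181.

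\bibitem[Sh]{Sh} M. Shen, \emph{Foliations and rational connectedness in positive characteristic}, J. Algebraic Geom. \textbf{19} (2010), 531--553.

\bibitem[To]{To} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. \textbf{29} (2016), 883--891.

\bibitem[Za]{Za} O. Zariski, \emph{On Castelnuovo's criterion of rationality $p_a=P_2=0$ of an algebraic surface}, Illinois J. Math. \textbf{2} (1958), 303--315.

\end{thebibliography}

\end{document}
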